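\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[totalwidth=440pt,totalheight=640pt]{geometry}
\usepackage{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Pp}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\sfm}{\mathrm{sf}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

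\title[Decay rates of exceptional ALG instantons]{Sharp asymptotics of Hitchin metrics and the decay rates of exceptional ALG gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find the exact rate at which the Hitchin metric becomes semiflat on the four-dimensional parabolic moduli spaces of types $E_6$, $E_7$ and $E_8$, for all weights and graded residues. Once the semiflat metric is translated by an explicit holomorphic section, the difference either vanishes or has size $R^{-1/2}e^{-\sqrt{N/b}\,R}$. Here $b$ is the imaginary part of the limiting period, and $N$ belongs to $\{1,3\}$, $\{1,2,4\}$ or $\{1,3,4\}$, respectively. Each value is attained by a complete ALG gravitational instanton. Without the translation, the optimal order of decay is two. The first correction is a sum of Bessel functions over the weights of $\mathbf{27}$, $\mathbf{56}$ or $\mathbf{248}\oplus\mathbf1^{\oplus3}$. We deduce these results from an exact formula: near infinity the metric is given by the integral equation of Gaiotto--Moore--Neitzke, with coefficients that are computed by a spectral network and are characters of the exceptional group.
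\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Three families of parabolic Higgs bundles on the sphere with three punctures, of ranks $n=3,4,6$, are attached to the root systems $E_6,E_7,E_8$. Cao proved that their moduli spaces account for all ALG gravitational instantons of cone angle $2\pi/n$~\cite{Cao}. The analytic theorem behind this result fixes the weights and residues and bounds the difference between the Hitchin and semiflat metrics at distance $R$. The bound is $O(R^{-\nu})$ for every $\nu<1/4$, and $O(e^{-cR})$ with an unspecified $c>0$ when the residues vanish~\cite[Theorems~1.2 and~1.4]{Cao}. We compute this difference exactly. After a translation along the fibers it is exponentially small for every parameter. We determine its first term and list all the exponents that occur.

Gaiotto--Moore--Neitzke conjectured that an integral equation produces the Hitchin metric from the semiflat metric and a collection of BPS indices~\cite{GMN,GMNwkb}, which in higher rank are counted by spectral networks~\cite{GMNnet}. For compact curves, polynomial estimates for the difference of the metrics are due to Mazzeo--Swoboda--Weiss--Witt~\cite{MSWW}. Exponential estimates are due to Dumas--Neitzke, Fredrickson and Mochizuki~\cite{DN,Fredrickson,MocMetric}. Fredrickson--Mazzeo--Swoboda--Weiss treated parabolic bundles of rank two and obtained the optimal exponent in the strongly parabolic case with four punctures~\cite{FMSW}. Cao treated a strongly parabolic family of rank three~\cite{CaoThree} and the four-dimensional wild families of rank two~\cite{CaoWild}.

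The integral equation itself has been studied by Garza and by Fredrickson--Zimet~\cite{Garza,FZ}. Holdt used holonomy coordinates to construct a twistorial metric for weakly parabolic bundles of rank two~\cite{Holdt}. Kontsevich--Soibelman described convergent wall-crossing data as gluing data for tube domains in a complex torus~\cite{KS}, and our construction of Darboux charts follows their point of view.

In physics, the three families describe the Minahan--Nemeschansky theories. Hollands--Neitzke and Hao--Hollands--Neitzke computed BPS indices of types $E_6$ and $E_7$ from spectral networks and observed that they form representations of the exceptional group~\cite{HN,HHN}; see also~\cite{DMS}. Tripathy--Zimet extracted constraints on these indices from a second-order expansion of K3 metrics about flat orbifolds~\cite{TZ}. The appearance of $\mathbf{27}$, $\mathbf{56}$ and $\mathbf{248}$ below confirms the predictions of these papers at the level of the $L^2$ metric.

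\subsection{The moduli spaces and their decay rates}

We keep the normalizations of~\cite{Cao}. The punctures are $D=\{0,1,\infty\}\subset\Pp^1$. The flag at $p$ has $e_p$ steps of equal dimension, with $e_p$ as in Table~\ref{tab}. Its weights are $\alpha_{p,j}$ and its scalar graded residues are $\sigma_{p,j}$, where $0\le j<e_p$. We write $\M_{\alpha,\sigma}$ for the moduli space and $g_H$ for its Hitchin metric.

\begin{table}[ht]
\centering
\begin{tabular}{c|c|c|c|c|c}
$n$&$(e_0,e_1,e_\infty)$&Type&$\tau_\infty$&$V_\beta$&$\mathcal N_n$\\ \hline
$3$&$(3,3,3)$&$E_6$&$e^{2\pi\ii/3}$&$\mathbf{27}$ or $\overline{\mathbf{27}}$&$\{1,3\}$\\
$4$&$(4,4,2)$&$E_7$&$\ii$&$\mathbf{56}$&$\{1,2,4\}$\\
$6$&$(6,3,2)$&$E_8$&$e^{2\pi\ii/3}$&$\mathbf{248}\oplus\mathbf1^{\oplus3}$&$\{1,3,4\}$
\end{tabular}
\caption{The three families and their possible decay exponents.}\label{tab}
\end{table}

Let $\mathfrak h$ be the space of real arrays indexed by $(p,j)$ with sum zero at each puncture, and put $(\alpha|\sigma)=\sum_{p,j}\alpha_{p,j}\sigma_{p,j}$. Thus $\alpha\in\mathfrak h$ and $\sigma\in\mathfrak h_\C$. The integer arrays with equal sums at the three punctures project onto a root lattice $Q\subset\mathfrak h$ of the indicated type~\cite[Lemma~9.1]{Cao}. Its Weyl group is $W$.

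The open alcove $\mathscr A$ is defined by $\alpha_{p,0}<\dots<\alpha_{p,e_p-1}<\alpha_{p,0}+1$. A parameter in $\overline{\mathscr A}\times\mathfrak h_\C$ is \emph{admissible} if no root $\nu$ satisfies both $(\nu|\alpha)\in\Z$ and $(\nu|\sigma)=0$. Admissible parameters give the complete instantons~\cite[Theorems~1.4 and~1.6]{Cao}. We let $\mathscr P$ be the union of $\mathscr A\times\mathfrak h_\C$ and the admissible set.

We work on the $n$-fold cover of the end on which the Hitchin coordinate is a constant multiple of $\lambda^n$, and put $T=|\lambda|$. The fiber over $\lambda$ is $\operatorname{Pic}^n(Y_\lambda)$, where $\pi:Y_\lambda\to\Pp^1$ is the normalized spectral curve, of genus one. Cycles on $Y_\lambda$ will always avoid the preimages of small fixed discs about $D$. Let $Z_\gamma=\int_\gamma\eta$ be the periods of the spectral differential. We scale $\lambda$ so that
\[
 H_1(Y_\lambda,\Z)=\Gamma=\Z+\tau_\infty\Z,\qquad Z_\gamma\sim\lambda\gamma .
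\]
The basis $A=1$, $B=\tau_\infty$ has intersection number $\langle A,B\rangle=1$. We put $\tau=Z_B'/Z_A'$, $b=\im\tau_\infty$ and $R=2\sqrt b\,T$.

For a spectral line bundle $L$, the flat unitary connection on $L\otimes\pi^*\mathcal O(-1)$ has holonomies $e^{-\ii\theta_\gamma}$. The semiflat metric $g_\sfm$ has K\"ahler and holomorphic symplectic forms
\begin{equation}\label{eq:sf}
 \omega_\sfm=2\ii\im\tau\,\dd Z_A\wedge\dd\bar Z_A+\dd\theta_A\wedge\dd\theta_B,\qquad
 \Omega=2\ii\,\dd Z_A\wedge(\dd\theta_B-\tau\,\dd\theta_A).
\end{equation}
Replacing $Z_\gamma$ by $\lambda\gamma$ gives the flat ALG model $g_0$. Norms and covariant derivatives on the end refer to $g_0$.

The angles have to be corrected by the weights. Over the disc about $p$, the curve $Y_\lambda$ consists of $n/e_p$ discs, each containing points above $p$ labelled by the eigenvalues $\sigma_{p,j}$. Let $\psi_\lambda$ be the differential of the third kind that has imaginary periods and has residue $\alpha_{p,j}$ at each of these points. Residues are added when points coincide. We set
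\begin{equation}\label{eq:hat}
 \hat\theta_\gamma=\theta_\gamma-\ii\int_\gamma\psi_\lambda,
\end{equation}
and define $\hat g_\sfm$ and $\hat\omega_\sfm$ by using $\hat\theta$ in~\eqref{eq:sf}. This is the usual way in which weights enter a limiting configuration; compare~\cite{FMSW,CaoWild}. If $\sigma=0$, then $\hat g_\sfm=g_\sfm=g_0$. Finally, we put $\alpha^\circ_{p,j}=(2j+1-e_p)/(2e_p)$.

\begin{theorem}\label{thm:rates}
Let $(\alpha,\sigma)\in\mathscr P$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\sigma=0$ and $\alpha\in W\alpha^\circ+Q$, then $g_H=g_0$ near infinity. These parameters are not admissible.
\item Otherwise there are $N\in\mathcal N_n$ and positive constants $c,C_k$ such that, for large $r$ and all $k\ge0$,
\[
 \max_{R=r}|g_H-\hat g_\sfm|\ge c\,r^{-1/2}e^{-\sqrt{N/b}\,r},\qquad
 \max_{R=r}|\nabla^k(g_H-\hat g_\sfm)|\le C_k\,r^{-1/2}e^{-\sqrt{N/b}\,r}.
\]
\item Every $N\in\mathcal N_n$ occurs for some admissible parameter.
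\end{enumerate}
\end{theorem}

We prove this theorem in Section~\ref{sec:rates}. The next statement shows that $N=1$ for generic parameters. For $|\beta|=1$ we use the representation $V_\beta$ of Table~\ref{tab}; for $n=3$ the choice between the two duals is specified in Proposition~\ref{prop:short}. We write $K_0$ for the modified Bessel function.

\begin{theorem}\label{thm:leading}
Let $N_1=3,2,3$ for $n=3,4,6$. For $(\alpha,\sigma)\in\mathscr P$, the K\"ahler form of $g_H$ satisfies
\begin{multline*}
 \omega_I=\hat\omega_\sfm-\frac{\ii}{\pi}\,\partial\bar\partial
 \sum_{|\beta|=1}\ \sum_{\nu}
 \cos\bigl(\hat\theta_\beta-2\pi(\nu|\alpha)\bigr)\,
 K_0\bigl(2|Z_\beta-2\pi\ii(\nu|\sigma)|\bigr)\\
 +O\bigl(R^{-1/2}e^{-\sqrt{N_1/b}\,R}\bigr),
\end{multline*}
where $\nu$ runs through the weights of $V_\beta$ with multiplicity. The bound on the remainder holds for derivatives of every order. The constants depend only on the order, on $n$ and on a bound for $|\sigma|$.
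\end{theorem}

\begin{corollary}\label{cor:two}
In the uncorrected coordinates $(\lambda,\theta)$ we have
\[
 |\nabla^k(g_H-g_\sfm)|+|\nabla^k(g_H-g_0)|\le C_kR^{-2-k},
\]
and likewise for the three K\"ahler forms, with the same uniformity. If $(\alpha|\sigma)\ne0$, then $|g_H-g_\sfm|\ge cR^{-2}$ for large $R$.
\end{corollary}

Thus the spectral chart already has order two, and the diffeomorphism in~\cite[Theorems~1.3 and~1.4]{Cao} can be taken to be the identity. Both statements are proved in Section~\ref{sec:metric}.

\subsection{The exact metric on the end}

For $\zeta\in\C^*$ we put
\[
 m_{p,j}(\zeta)=\exp2\pi\ii\bigl(\alpha_{p,j}+\zeta^{-1}\sigma_{p,j}-\zeta\bar\sigma_{p,j}\bigr).
\]
For $0<k<e_p$, let $\chi_{p,k}$ be the $k$th elementary symmetric function of the numbers $m_{p,j}$ at $p$. In~\eqref{eq:wall} we attach to each primitive $\beta\in\Gamma$ a \emph{wall function}
\[
 f_\beta(x)=\exp\sum_{k\ge1}k\,c_{k\beta}\,x^k .
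\]
Each $c_\beta$ is a polynomial in the $\chi_{p,k}$, computed by a finite recursion, and so defines a function $c_\beta(\zeta)$. The integer $N$ in Theorem~\ref{thm:rates} is the least value of $|\beta|^2$ for which $c_\beta(\zeta)\not\equiv0$.

\begin{theorem}\label{thm:GMN}
There is a constant $T_0$, depending only on $n$, with the following property. For $(\alpha,\sigma)\in\mathscr P$ there are smooth angular coordinates $\vartheta$ on the fibers over $T\ge T_0(1+|\sigma|)$ such that the assertions below hold on every sector $|\arg\lambda-\phi|\le\pi/6$. Put $\mathsf r_\beta=\R_{>0}e^{\ii\phi}\beta$ and $\X^0_\gamma=\exp(-Z_\gamma/\zeta-\ii\vartheta_\gamma-\zeta\bar Z_\gamma)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The system
\begin{equation}\label{eq:GMN}
 \log\frac{\X_\gamma(\zeta)}{\X^0_\gamma(\zeta)}
 =\frac1{4\pi\ii}\sum_{\beta\in\Gamma}\langle\gamma,\beta\rangle
 \int_{\mathsf r_\beta}\frac{\zeta'+\zeta}{\zeta'-\zeta}\,
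 c_\beta(\zeta')\X_\beta(\zeta')\frac{\dd\zeta'}{\zeta'},
\end{equation}
imposed for $\gamma\ne0$ and $\zeta\in\mathsf r_\gamma$, has a unique solution whose left side is bounded by $|\gamma|$. It is the limit of the iteration starting at $\X^0$.
\item For almost every value of $\arg\zeta$, the right side of~\eqref{eq:GMN} defines $\X_A$ and $\X_B$, and
\begin{equation}\label{eq:Darboux}
 \frac{\Omega}{2\zeta}-\omega_I-\frac{\zeta\bar\Omega}2=\dd\log\X_A\wedge\dd\log\X_B .
\end{equation}
\item Along these rays $e^{Z_\gamma/\zeta}\X_\gamma$ has a limit $e^{-\ii\Upsilon_\gamma}$ as $\zeta\to0$. The spectral line bundle is recovered from $\hat\theta_B-\tau\hat\theta_A=\Upsilon_B-\tau\Upsilon_A$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:Weyl}
Every coefficient of every $f_\beta$ is a virtual character of the simply connected group of type $E_6$, $E_7$ or $E_8$, evaluated at $\exp2\pi\ii(\alpha+\zeta^{-1}\sigma-\zeta\bar\sigma)$.
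\end{theorem}

These theorems are proved in Sections~\ref{sec:metric} and~\ref{sec:rates}. Equation~\eqref{eq:GMN} is that of~\cite{GMN}, with the flavor charges summed into $c_\beta$ and with contours that do not depend on the residues. We make no claim about the equation on the compact part of the moduli space. The indices are defined by the spectral network, and we do not compare them with the Donaldson--Thomas invariants of a category.

\subsection{Outline of the proof}

We do not glue approximate harmonic metrics. The base curve is the quotient of a flat torus, and along a suitable closed geodesic the flat connection of the twistor family has one dominant eigenvalue. These eigenvalues are holomorphic coordinates on narrow sectors of the end, exponentially close to the semiflat coordinates. The punctures enter only through a residue computation, which produces~\eqref{eq:hat}.

A nonlinear Cousin problem merges the sectorial coordinates into Darboux charts over half-planes. These are unique, because a bounded Laurent series over a half-plane of irrational slope is constant. The same argument gives canonical frames of the flat bundle. The Stokes multipliers of the frames obey the rules of a spectral network, and they determine the jumps of the charts. Cauchy's formula then yields~\eqref{eq:GMN}.

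To list the exponents we must know where the first few $c_\beta$ vanish together. The Torelli theorem makes them Weyl invariant, and the network bounds their weights. It follows that the squared gradient of the first coefficient lies in the ideal they generate. At a real common zero this gradient vanishes, which determines all the fundamental characters.

Sections~\ref{sec:charts} and~\ref{sec:Stokes} construct the charts and compute their jumps. Section~\ref{sec:metric} compares the metrics, and Section~\ref{sec:rates} classifies the rates. The appendix evaluates the first coefficients.

\section{Preliminaries}

We state the results that we use from~\cite{Cao} and~\cite{Moc}, and then define the wall functions. We put $\Sigma=1+|\sigma|$ and always assume that $T/\Sigma$ is large. For $v,y\in\C$ we write $v\cdot y=\re(\bar vy)$. A direction in $\C$ is \emph{rational} if it contains a vector of $\Gamma$.

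\subsection{Spectral data and the semiflat metric}

For $\sigma=0$ the spectral curve is $\C/\Gamma$ and $\eta=\lambda\,\dd y$, where $y=0$ lies over the puncture $0$. The projection to $\Pp^1$ is induced by the quotient map $z:\C\to\C/G$, where $G=\Gamma\rtimes\Z/n$. The points over $p$ are the rotation centers of order $e_p$. We write $\C^\circ$ for the complement of all centers.

The following facts are contained in~\cite[Propositions~3.3 and~3.4, Lemmas~3.5 and~3.7]{Cao}. Over a compact subset of $\Pp^1\setminus D$, the covering $Y_\lambda$ is identified with $\C/\Gamma$ when $\sigma/\lambda$ is small, and
\begin{equation}\label{eq:periods}
 \eta=\lambda\bigl(\dd y+O(|\sigma/\lambda|^2)\bigr),\qquad
 Z_\gamma=\lambda\bigl(\gamma+O(|\gamma||\sigma/\lambda|^2)\bigr).
\end{equation}
The errors are holomorphic in $\sigma/\lambda$. The form $\dot\eta=\partial_\lambda\eta$ is holomorphic and nowhere zero on $Y_\lambda$.

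Let $x$ be a coordinate at $p$, let $e=e_p$, and let $\Delta\subset Y_\lambda$ be one of the discs above the disc about $p$. Writing $\eta=w\,\dd x/x$ gives a coordinate $w$ on $\Delta$, and
\begin{equation}\label{eq:local}
 x=x(w)=\lambda^{-e}\,U(w/\lambda,\sigma/\lambda)^{-1}\prod_j(w-\sigma_{p,j})
\end{equation}
for a holomorphic unit $U$. The integral of $\eta$ over $\partial\Delta$ vanishes. If $l$ generates $L$ on $\Delta$, the sections $\prod_{i<j}(w-\sigma_{p,i})\,l$, taken over all $j$ and $\Delta$, form a frame of $E=\pi_*L$ adapted to the flag. We call it the \emph{Newton frame}.

\begin{lemma}\label{lem:shift}
The expression $Z_A'(\hat\theta_B-\theta_B)-Z_B'(\hat\theta_A-\theta_A)$ is a holomorphic function of $\sigma/\lambda$, equal to $2\pi n(\alpha|\sigma)/\lambda+O(|\sigma/\lambda|^2)$.
\end{lemma}

\begin{proof}
By the reciprocity law for differentials of the first and third kinds, the expression equals $2\pi\sum_{p,\Delta,j}\alpha_{p,j}\int_{w=0}^{w=\sigma_{p,j}}\dot\eta$. We may use a separate base point in each $\Delta$ because the weights there have sum zero. By~\eqref{eq:local}, $\dot\eta=\partial_\lambda\log(\lambda^eU)\,\dd w=\lambda^{-1}(e+O(|\sigma/\lambda|))\,\dd w$ on the paths of integration. There are $n/e$ discs over $p$.
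\end{proof}

Hence $\hat g_\sfm$ is the translate of $g_\sfm$ by a holomorphic section. It is hyperk\"ahler, with the same complex structure $I$ and the same form $\Omega$.

\subsection{Harmonic metrics and flat connections}

On the end, $g_H$ is a smooth hyperk\"ahler metric with complex structure $I$ and with $\omega_J+\ii\omega_K=\Omega$. Solutions of Hitchin's equations can be chosen locally to depend smoothly on the point~\cite[Propositions~6.3, 6.5, 8.7 and~8.13]{Cao}. Let $h$ be the harmonic metric and $D_h$ its Chern connection. Put
\[
 \nabla_\zeta=D_h+\zeta^{-1}\Phi+\zeta\Phi^\dagger,\qquad
 \Omega_\zeta=\frac{\Omega}{2\zeta}-\omega_I-\frac{\zeta\bar\Omega}2,\qquad
 \rho=|\zeta|+|\zeta|^{-1}.
\]
The formulas of~\cite[Section~2.3]{Cao} show that the variation of the flat connection $\nabla_\zeta$ is complex linear for
\[
 I_\zeta=\frac{(1-|\zeta|^2)I+2\re\zeta\,J+2\im\zeta\,K}{1+|\zeta|^2},
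\]
and that $\Omega_\zeta$ is the trace pairing of two variations. Thus $\Omega_\zeta$ is $I_\zeta$-holomorphic. Any gauge-invariant holomorphic function of finitely many parallel transports of $\nabla_\zeta$ is holomorphic on the twistor space, jointly in the point and in $\zeta$.

For $\hat g_\sfm$, the form corresponding to $\Omega_\zeta$ is $\dd\log\X_A^\sfm\wedge\dd\log\X_B^\sfm$, where
\[
 \X^\sfm_\gamma=\exp(-Z_\gamma/\zeta-\ii\hat\theta_\gamma-\zeta\bar Z_\gamma).
\]
Both metrics give the same volume form $\Omega_\zeta\wedge\bar\Omega_\zeta=\rho^2\,\Omega\wedge\bar\Omega/4$.

At a puncture we need only the behavior of one harmonic metric at a time~\cite[Propositions~4.9, 4.10 and~8.5]{Cao}. Let $(l_a)$ be a holomorphic frame adapted to the flag, and let $\mathsf A,\mathsf B$ be the diagonal matrices of weights and residues. In the frame $|x|^{-\alpha_a}l_a$, the matrix of $x\Phi(\partial_x)$ tends to $\mathsf B$, and that of $h$ tends to a positive matrix commuting with $\mathsf A$ and $\mathsf B$. The errors and their cylindrical derivatives are $O(|x|^\epsilon)$ for some $\epsilon>0$. For boundary weights, one first multiplies some $l_a$ by integer powers of $x$, shifts their weights accordingly, and makes a constant change of basis among vectors of equal weight. In either case, in the original frame,
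\begin{equation}\label{eq:puncture}
 h\asymp\diag(|x|^{2\alpha_a}),\qquad
 D_h=\dd+\bigl(\mathsf A+O(|x|^\epsilon)\bigr)\frac{\dd x}x,
\end{equation}
where the error is measured with $h$.

Away from the punctures we use Mochizuki's decoupling estimate~\cite[Sections~2.1--2.2]{Moc}. Suppose that on a disc the eigenvalues of a harmonic bundle stay within $d/100$ of constants whose least separation is $d\ge1$ and whose moduli are at most $C_0d$. Then on a smaller disc the eigenprojections $\Pi$ of $\Phi$ satisfy $|\Pi-\Pi^\dagger|+|D_h\Pi|\le Ce^{-cd}$. The constants depend only on the rank, $C_0$ and the discs. By~\eqref{eq:periods}, on each compact subset of $\Pp^1\setminus D$ we obtain
\begin{equation}\label{eq:Moc}
 |\Pi-\Pi^\dagger|+|D_h\Pi|\le Ce^{-cT},
\end{equation}
with constants independent of the parameters and of $L$.

\subsection{Chords and wall functions}\label{sec:chords}

For $g\in G$, let $a_g$ be its linear part and $\angle g\in[0,2\pi)$ its angle. A rotation $g$ has a center $q_g$. If this center lies over $p$ and $\angle g=2\pi k/e_p$, we put $\chi_g=\chi_{p,k}$. A \emph{chord} is a pair $(y,gy)$ with $y\in\C^\circ$ and $g\ne1$. We consider functions $\mu$ on chords that satisfy two rules.
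\begin{enumerate}[label=\textup{(R\arabic*)}]
\item If $g$ is a rotation and $y$ is close to $q_g$, then $\mu(y,gy)=\chi_g$.
\item Let $y_0,\dots,y_l$ be all points of an orbit on the chord $(y_0,y_l)$, in order. Let $y_i'$ be the corresponding points of a sufficiently close orbit. Then
\[
 \mu(y_0,y_l)=\sum\pm\,\mu(y'_{i_0},y'_{i_1})\cdots\mu(y'_{i_{k-1}},y'_{i_k}).
\]
The sum is over those $0=i_0<\dots<i_k=l$ for which the broken line turns strictly clockwise at each interior vertex. The sign is $(-1)^{\lfloor\Theta/2\pi\rfloor}$, where $\Theta$ is the sum of the angles $\angle g$ of the $k$ chords.
\end{enumerate}
The second rule is the wall-crossing formula of Cecotti--Vafa~\cite{CV}, which governs the joints of a spectral network~\cite{GMNnet}. It shows that $\mu$ is locally constant at any chord with no orbit point in its interior. The first rule has the same form as the Stokes data of the Toda equations~\cite{GH}.

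\begin{lemma}\label{lem:recursion}
On chords of irrational direction, every solution of \textup{(R1)} and \textup{(R2)} is given by integral polynomials in the $\chi_{p,k}$. These depend only on the $G$-orbit of the chord, and $\mu(y,gy)=\chi_g+O(\chi^2)$.
\end{lemma}

\begin{proof}
Fix an irrational direction $u$. The chord $(y,gy)$ has direction $u$ exactly when $g$ is a rotation and $y$ lies on the ray $q_g+\R_{>0}u/(a_g-1)$. This ray contains no center. Along it $\mu(y,gy)$ is locally constant, except where another ray crosses. Rays of rotations with different angles are transverse, and those with equal angles are disjoint. So modulo $\Gamma$ there are finitely many crossings at which the chord has bounded length.

At a crossing, apply (R2) to all subchords, with $y$ moved slightly backwards or forwards along the ray. These relations are unitriangular. They express the value at the crossing, and the value just after it, as the value just before it plus an integral combination of products
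\begin{equation}\label{eq:products}
 \mu(y_0,y_{i_1})\cdots\mu(y_{i_{k-1}},y_l),\qquad k\ge2,
\end{equation}
taken at the crossing. The factors belong to shorter chords of direction $u$. Induction on the length, starting from (R1), proves the lemma.
\end{proof}

Now let $\beta\in\Gamma$ be primitive. For a rotation $g$, put $d_g=\beta/(a_g-1)$ and $y_t=q_g+td_g$, so that $gy_t=y_t+t\beta$. The oriented lines $q_g+\R d_g$ are the \emph{streets}. They form a locally finite arrangement, which is tiled by the segments $\{y_t:0<t<1\}$. At a point $y=y_t\in\C^\circ$ lying on only one street, we set
\[
 \mathsf a_g=\sum_{k\ge0}\mu(y,gy+k\beta)x^k,\qquad
 \mathsf b_g=\sum_{k\ge1}\mu(gy,y+k\beta)x^k .
\]
Superscripts $l$ and $r$ denote the values of the coefficients when $y$ is moved slightly to the left or right of the street. The point $gy$ then moves to the same side of $y+\R\beta$. The displaced chords contain no other orbit point and can be taken irrational, so Lemma~\ref{lem:recursion} computes these values. We define
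\begin{equation}\label{eq:wall}
 \log f_\beta(x)=\frac12\sum_{[g]}\int_0^1\log\bigl(1+\mathsf a^r_g\,\mathsf b^l_g\bigr)(y_t)\,\dd t,
\end{equation}
where $[g]$ runs through the finitely many $\Gamma$-conjugacy classes of rotations. This is the formula of~\cite{GMNnet} for two-way streets, written for the flat orbifold.

Proposition~\ref{prop:rules} provides solutions of the rules for a Zariski dense set of values of the $\chi_{p,k}$. Hence these polynomials do not depend on the displacements chosen. By symmetry, $c_{a\beta}=c_\beta$ when $a^n=1$.

We will also use the rotation $g^\vee(y)=g^{-1}y+\beta$. The substitution $y\mapsto gy$ takes the segment of $g$ to that of $g^\vee$, replaces $t$ by $1-t$, and preserves the integrand in~\eqref{eq:wall}. Moreover $d_g+d_{g^\vee}=-\beta$.

\section{Holonomy and Darboux coordinates}\label{sec:charts}

We first compute the holonomy of the decoupled connection exactly. We then pass to $\nabla_\zeta$ and build charts on sectors and on half-planes. In this section the constants are independent of the parameters, of the point of the end, and of $\zeta$.

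\subsection{The projected connection}

Put $D^\dec=\sum\Pi D_h\Pi$. We regard it as a connection on $L$ away from the ramification points and from $\pi^{-1}(D)$. A related use of this projection in rank two appears in~\cite{CaoWild}.

The square of $L_0=\pi^*\mathcal O(1)$ is $\pi^*T\Pp^1$. Let $\nabla^0$ be the connection on $L_0$ for which the square roots of $\dd\pi/\dot\eta$ are parallel. Its holonomy along a loop is the sign acquired by $\sqrt{z'(y)}$.

\begin{lemma}\label{lem:projected}
The connection $D^\dec$ is the tensor product of $\nabla^0$ and a flat connection with holonomies $e^{-\ii\Upsilon_\gamma}$, where $\Upsilon=\hat\theta+qZ'$ for a complex number $q=O(e^{-cT})$.
\end{lemma}

\begin{proof}
In a holomorphic frame, write $D_h=\dd+a$, so that $\bar\partial a=-[\Phi,\Phi^\dagger]$. Then $\tr(Sa)$ is holomorphic for every holomorphic endomorphism $S$ commuting with $\Phi$. Taking $S=\Pi$ in an eigenframe shows that $D^\dec$ is a holomorphic connection.

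On a disc $\Delta$ we use the Newton frame. Let $F(\omega,x)$ be the monic polynomial in $\omega$ whose roots are the values of $w$ above $x$. The vector $l$ on the sheet $w$ is represented by the Lagrange polynomial $F(\omega,x)/((\omega-w)F_\omega(w,x))$, and $\Pi$ is evaluation at $\omega=w$. The connection form of $D^\dec$ in the frame $l$ is therefore
\[
 -\frac{F_{\omega\omega}(w,x)}{2F_\omega(w,x)}\,\dd w+\tr(\Pi a).
\]
Since $F$ is a unit times $x(\omega)-x$, the first term is $-\frac12\dd\log x'(w)$ plus a form holomorphic on $\Delta$. The same is true of the connection form of $\nabla^0$.

For a holomorphic function $\varphi$ on $\Delta$, let $S_\varphi$ be the endomorphism of $E$ given by $\varphi$ on $\Delta$ and by zero on the other discs. At $x=0$ it is triangular, with diagonal entries $\varphi(\sigma_{p,j})$ on the block of $\Delta$. It is thus bounded for $h$. Shrinking the circle of integration and using~\eqref{eq:puncture}, we get
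\[
 \oint_{\partial\Delta}\varphi\tr(\Pi a)=\oint\tr(S_\varphi a)
 =2\pi\ii\sum_j\alpha_{p,j}\varphi(\sigma_{p,j})
 =\oint_{\partial\Delta}\varphi\,\psi_\lambda .
\]
Hence $\tr(\Pi a)-\psi_\lambda$ extends holomorphically from a neighborhood of $\partial\Delta$ to $\Delta$.

It follows that, outside the discs, the induced connection on $L\otimes L_0^{-1}$ is the flat unitary connection plus $\psi_\lambda+\ii q\dot\eta$ for a constant $q$. This gives the holonomies. By~\eqref{eq:Moc}, $D^\dec$ is within $O(e^{-cT})$ of the unitary connection $D_h$. Thus $\im(qZ'_A)$ and $\im(qZ'_B)$ are $O(e^{-cT})$, and so is $q$.
\end{proof}

\subsection{Dominant eigenvalues}

Let $\T=\operatorname{Hom}(\Gamma,\C^*)$. We define $\val:\T\to\C$ by $|X_\gamma|=e^{-\val(X)\cdot\gamma}$ and put $\T(U)=\val^{-1}(U)$. By~\eqref{eq:periods}, for each $\zeta$ the map $\X^\sfm$ identifies the end with $\T(U)$ for a neighborhood $U$ of infinity, and
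\begin{equation}\label{eq:v}
 v:=\val\X^\sfm=\rho\bigl(\bar\lambda\zeta/|\zeta|+O(|\sigma|^2/T)\bigr).
\end{equation}
We describe regions of the end by the position of $v$. Let $\nabla_\zeta^\dec$ be the connection $D^\dec+\zeta^{-1}\eta+\zeta\bar\eta$ on the eigenlines $L_y$.

\begin{lemma}\label{lem:WKB}
Fix a path in $\C^\circ$ starting at $y$. Suppose that its velocity makes an angle at most $\pi/(2n)$ with $-v$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $|\zeta|\le1$. For a vector at angle $O(e^{-cT})$ from $L_y$, transport by $\nabla_\zeta$ agrees with transport of its $L_y$-component by $\nabla_\zeta^\dec$, up to a relative error $O(e^{-cT})$.
\item If the path ends at $y+\gamma$, the holonomy of $\nabla_\zeta$ has a simple eigenvalue of largest modulus. Its eigenprojection is within $O(e^{-cT})$ of the projection $\Pi$ onto $L_y$. After division by the holonomy of $\nabla^0$, this eigenvalue is
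\[
 Y_\gamma=\exp\bigl(-Z_\gamma/\zeta-\ii\Upsilon_\gamma-\zeta\bar Z_\gamma+O(\rho^{-1}e^{-cT})\bigr)
\]
for $|\zeta|\le1$. For $|\zeta|\ge1$ the same holds with $\bar\Upsilon$ in place of $\Upsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|\zeta|\le1$. We have $\nabla_\zeta-\nabla_\zeta^\dec=(D_h-D^\dec)+\zeta\sum\bar\eta\,(\Pi^\dagger-\Pi)$, and the first term is off-diagonal. In a $D^\dec$-parallel eigenframe, transport is therefore governed by
\[
 \dot\xi=(\diag(a_k)+\mathcal E)\xi,\qquad
 \mathcal E=O(e^{-cT}),\qquad \mathcal E_{00}=O(|\zeta|e^{-cT}).
\]
Here the index $0$ refers to the sheet of the path. By~\eqref{eq:periods}, $\re a_k=-v\cdot(e^{2\pi\ii k/n}\dot y)+O(\rho|\sigma|^2/T)$. Hence $\re(a_0-a_k)\ge c\rho T$ for $k\ne0$.

While they are bounded by one, the ratios $r_k=\xi_k/\xi_0$ satisfy $\dot r_k=-(a_0-a_k)r_k+O(e^{-cT})$. Consequently
\[
 |r(s)|\le e^{-c\rho Ts}|r(0)|+C\rho^{-1}e^{-cT},\qquad
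 \frac{\dd}{\dd s}\log\xi_0=a_0+O\bigl(e^{-cT}(|\zeta|+|r|)\bigr).
\]
This proves (i).

In (ii), the projective return map sends the unit polydisc into a compact subset. It thus has an attracting fixed point, at which $r=O(\rho^{-1}e^{-cT})$. Integration and Lemma~\ref{lem:projected} give the eigenvalue. The dual equation along the reversed path gives the estimate for the projection.

For $|\zeta|\ge1$ we use the projections $\Pi^\dagger$ instead. The connection $\Pi^\dagger D_h$ on their images is $h$-dual to $\Pi D_h$, which replaces $\Upsilon$ by $\bar\Upsilon$.
\end{proof}

\begin{lemma}\label{lem:inverse}
Let $U\subset\C$ be a domain, and let $U'$ consist of its points at distance more than one from $\partial U$. Let $F:\T(U)\to\T$ satisfy $|\log(F(X)/X)|\le1/10$. If $F$ is holomorphic for some K\"ahler structure on the source and some complex structure near its image, then $F^{-1}(\T(U'))\to\T(U')$ is biholomorphic.
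\end{lemma}

\begin{proof}
The linear homotopy of logarithms shows that this map is proper of degree one. Each fiber is a compact analytic subset of a ball on which the K\"ahler form is exact, so it is finite. All local degrees have the same sign. Hence each fiber is one point, of multiplicity one.
\end{proof}

Divide $\C$ into $16n$ equal closed sectors $I_i$, numbered counterclockwise, with $I_{i-1}\cap I_i=\R_{\ge0}w_i$ and $|w_i|=1$. Let $I_i^+$ be a slightly wider open sector. Choose $y_0$ so that no rational line through it contains a center, and choose a basis of $\Gamma$ in each $-I_i$. We apply Lemma~\ref{lem:WKB} to the two corresponding segments from $y_0$ and extend multiplicatively.

This gives maps $Y^i$ to $\T$, defined over $I_i^+$ and holomorphic on the twistor space, with $\log(Y^i/\X^\sfm)=O(e^{-cT})$. By Lemma~\ref{lem:inverse} they are charts for $I_\zeta$. Thus
\[
 Y^i=Y^{i-1}\exp F_i(Y^{i-1}),\qquad F_i(X)=\sum_{\beta\in\Gamma}F_{i,\beta}(\zeta)X_\beta,
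\]
with coefficients in $\operatorname{Hom}(\Gamma,\C)$ that are holomorphic on $\C^*$. The function $F_i$ is bounded by one over a fixed cone about $w_i$, for $|v|\ge T_1\rho\Sigma$, and it tends to zero at infinity. Cauchy's inequalities give
\begin{equation}\label{eq:F}
 |F_{i,\beta}|\le e^{T_1\rho\Sigma|\beta|},\qquad
 F_{i,\beta}=0\ \text{ unless }\ \beta\ne0\text{ and }w_i\cdot\beta\ge c|\beta| .
\end{equation}

\subsection{Charts over half-planes}

For $|u|=1$ put $H_u(s)=\{v:v\cdot u\ge s\}$. The sectors divide $H_u(s)$ into pieces $P_j$, which we number by consecutive integers. They are separated by the rays $S_i=P_{i-1}\cap P_i$. For a Laurent series and a set $P\subset\C$ we use the submultiplicative norm
\[
 \Bigl\|\sum a_\beta X_\beta\Bigr\|_P=\sum|a_\beta|\sup_{v\in P}e^{-v\cdot\beta}.
\]
Given series $g_i$, let $g_i^+$ consist of the terms with $\beta\cdot\ii u\ge0$, and let $g_i^-=g_i-g_i^+$. We have $P_j\subset S_i+\R_{\ge0}\ii u$ for $j\ge i$, and $P_j\subset S_i-\R_{\ge0}\ii u$ for $j<i$. Hence
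\begin{equation}\label{eq:Cousin}
 h_j=\sum_{i\le j}g_i^+-\sum_{i>j}g_i^-
 \quad\text{satisfies}\quad
 h_i-h_{i-1}=g_i,\qquad\|h_j\|_{P_j}\le\sum_i\|g_i\|_{S_i}.
\end{equation}

\begin{proposition}\label{prop:half}
For every irrational unit vector $u$ there is a $\T$-valued chart $\X^u$ over $H_u(T_2\rho\Sigma)$, holomorphic on the twistor space, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\log(\X^u/\X^\sfm)=O(e^{-cT}+e^{-c\,v\cdot u})$. For fixed $\zeta$ this determines $\X^u$.
\item At a fixed point of the end, let $\zeta$ tend to $0$ or $\infty$ with $v\cdot u\ge|v|/10$. Then $e^{Z_\gamma/\zeta+\zeta\bar Z_\gamma}\X^u_\gamma$ tends to $e^{-\ii\Upsilon_\gamma}$ or $e^{-\ii\bar\Upsilon_\gamma}$, respectively.
\item We have $\Omega_\zeta=\dd\log\X^u_A\wedge\dd\log\X^u_B$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $s/(\rho\Sigma)$ is large, then~\eqref{eq:F} gives $\sum_\beta|F_{i,\beta}|e^{2|\beta|}\|X_\beta\|_{S_i}\le e^{-cs}$. Substituting $g_i=F_i(Xe^{h_{i-1}})$ in~\eqref{eq:Cousin} therefore defines a contraction of the ball $\max_j\|h_j\|_{P_j}\le1$. Its fixed point is holomorphic in $\zeta$. As a Laurent series it does not change when $s$ increases, so $h_j=O(e^{-c\val(X)\cdot u})$.

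The maps $X\mapsto(Y^j)^{-1}(Xe^{h_j(X)})$ agree over the rays $S_i$. They define a continuous map that is holomorphic off finitely many smooth real hypersurfaces, hence holomorphic. By Lemma~\ref{lem:inverse} it has an inverse $\X^u$ over a smaller half-plane. The estimate in (i) and the limits in (ii) follow from Lemma~\ref{lem:WKB}.

A bounded holomorphic function on $\T(H_u(s))$ has all its exponents in $\R_{\ge0}u$. Since $u$ is irrational, such a function is constant. This proves uniqueness.

Finally, write $\Omega_\zeta=\mathcal J\,\dd\log\X^u_A\wedge\dd\log\X^u_B$. The two metrics have the same volume form. By (i), the integral of $|\mathcal J|^2$ over the tube above a disc of radius $r$ thus lies between the volumes of the tubes of radii $r-1$ and $r+1$. The mean value inequality shows that $\mathcal J$ is bounded, hence constant. Letting $r\to\infty$ gives $|\mathcal J|=1$. Integration over a Hitchin fiber gives $4\pi^2\mathcal J=\int\omega_I>0$.
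\end{proof}

Let $u'$ be another irrational direction, counterclockwise from $u$ by at most $\pi/4$. The function $\log(\X^{u'}/\X^u)$ is bounded over the intersection of the two half-planes, and it tends to zero along $\R_{>0}u$. Hence
\begin{equation}\label{eq:jump}
 \log\frac{\X^{u'}_\gamma}{\X^u_\gamma}=\sum_\beta k_\beta(\gamma)\X^u_\beta,\qquad |k_\beta|\le e^{C\rho\Sigma|\beta|},
\end{equation}
where $\beta$ runs through the nonzero lattice vectors in the cone spanned by $u$ and $u'$.

This sum is small when the cone contains only long vectors. So $\X^u$ is continuous at irrational directions, and it has one-sided limits $\X^-$ and $\X^+$ at the direction of a primitive $\beta$. We let $+$ denote the counterclockwise side. The limits are Darboux charts, and they differ by a map $X\mapsto X\exp k(X_\beta)$. With $x=X_\beta$, the logarithmic Jacobian of this map is $1+xk'(x)(\beta)$. It must equal one, so $k(x)(\beta)=0$. Therefore
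\begin{equation}\label{eq:tilde}
 \X^+_\gamma=\X^-_\gamma\,\tilde f_\beta(\X^-_\beta)^{\langle\gamma,\beta\rangle},\qquad
 \log\tilde f_\beta(x)=\sum_{k\ge1}k\,\tilde c_{k\beta}(\zeta)x^k,\qquad
 |\tilde c_{k\beta}|\le e^{C\rho\Sigma k|\beta|},
\end{equation}
for functions $\tilde c_\beta$ holomorphic on $\C^*$.

\section{Stokes multipliers and wall functions}\label{sec:Stokes}

We now prove that $\tilde f_\beta=f_\beta$. We fix the parameters, and we fix $\zeta$ with $|\zeta|\le1$ such that the numbers $m_{p,j}(\zeta)$ at each puncture are distinct. For parameters in $\mathscr P$ this excludes only a discrete set of $\zeta$, which is harmless because both sides are holomorphic. Constants may now depend on these data. We note that $|v|\asymp T$.

\begin{lemma}\label{lem:monodromy}
The counterclockwise monodromy $M$ of $\nabla_\zeta$ about $p$ satisfies
\[
 \prod_j(\Id-m_{p,j}M)=0.
\]
\end{lemma}

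\begin{proof}
In the frame described before~\eqref{eq:puncture}, the connection form of $\nabla_\zeta$ is
\[
 \ii\mathsf A\,\dd\arg x+\zeta^{-1}\mathsf B\,\dd\log x+\zeta\bar{\mathsf B}\,\dd\log\bar x+O(|x|^\epsilon).
\]
So $M=\diag(m_{p,j}^{-1})+O(|x|^\epsilon)$, and its spectral projections are within $O(|x|^\epsilon)$ of the block projections. Let $S$ be the nilpotent part of $M$ on one generalized eigenspace. It is parallel and tends to zero. The model connection is scalar on the block, so $|\dd S|\le C|x|^\epsilon|S|$ in the cylindrical metric. Gronwall's inequality gives $S=0$.
\end{proof}

\subsection{Canonical frames}

Sections indexed by a point $y\in\C^\circ$ will depend on a square root of $z'(y)$ and will change sign with it. Unless stated otherwise, the root at $gy$ is $e^{-\ii\angle g/2}$ times the root at $y$. Composing this convention along a broken line gives the signs in (R2).

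Over each $I_i^+$, take the dominant eigenline in $E_{z(y_0)}$ of one of the two chosen loops. Glue these lines by the eigenprojections to a line bundle $\mathcal L$. For $z\notin D$ put $\mathcal V_z=\operatorname{Hom}(\mathcal L,E_z)$, with its norm multiplied by $e^{-v\cdot y_0}$. Up to factors $1+O(e^{-cT})$, we may identify $\mathcal L$ with $L_{y_0}$.

Transport by $\nabla_\zeta^\dec$ from $y_0$ to $y$, together with continuation of the square root, defines $s^\dec(y)\in\mathcal V_{z(y)}$. It is independent of the path by Lemma~\ref{lem:projected}. By~\eqref{eq:periods}, $|s^\dec(y)|\asymp e^{-v\cdot y}$.

For each $y$ and $i$, choose $\gamma\in\Gamma$ and a path from $y_0+\gamma$ to $y$ in $\C^\circ$ with velocity in $-I_i$. Let $s^i(y)$ be $Y^i_\gamma$ times transport by $\nabla_\zeta$ along this path, with the same rule for the sign. By Lemma~\ref{lem:WKB}, it agrees with $s^\dec(y)$ up to a relative error $O(e^{-c|v|})$. If $y_1,\dots,y_n$ represent the orbit over $z$ modulo $\Gamma$, then the $s^i(y_a)$ form a frame of $\mathcal V_z$. The matrices of changes of frame and of parallel transports are gauge-invariant holomorphic functions of transports. Thus $\mathcal V_z$ is a holomorphic bundle, and transport is holomorphic.

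We call a pair $\mathsf p=(z,u)$ \emph{good} if no chord in the orbit over $z$ has direction $u$. In particular $u$ is then irrational.

\begin{lemma}\label{lem:frames}
For a good pair $\mathsf p$, there are holomorphic sections $s^{\mathsf p}(y)$ of $\mathcal V_z$ over a half-plane $H_u(s)$, indexed by the orbit over $z$, such that
\[
 s^{\mathsf p}(y+\gamma)=\X^u_\gamma\,s^{\mathsf p}(y),\qquad
 s^{\mathsf p}(y)-s^\dec(y)=O(e^{-c\,v\cdot u}e^{-v\cdot y}).
\]
The exponent $c>0$ can be chosen independent of $u$ and locally uniform in $z$.
\end{lemma}

\begin{proof}
Write $s^i(y_a)=\sum_b(G_i)_{ab}s^{i-1}(y_b)$, and expand $G_i$ in the chart $\X^u$. To the monomial $X_\beta$ in the entry $(a,b)$ we assign the exponent $y_b+\beta-y_a$. With these exponents the norms $\|\cdot\|_P$ are still submultiplicative, and~\eqref{eq:Cousin} still holds.

Cauchy's inequalities on the unit neighborhood of $S_i$ give $\|G_i-\Id\|_{S_i}\le Ce^{-cs}$. A contraction therefore solves $h_i-h_{i-1}=-(\Id+h_i)(G_i-\Id)$, with $\|h_j\|_{P_j}\le Ce^{-cs}$ for all large $s$. The frames $(\Id+h_j)s^j$ agree over the rays $S_i$ and define $s^{\mathsf p}(y_a)$. The first formula defines the remaining sections.
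\end{proof}

Let $\mathsf p=(z,u)$ and $\mathsf p'=(z',u')$ be good pairs whose directions differ by at most $\pi/4$. Join $z$ to $z'$ by a path of length $\delta$ for the metric $|\dd y|$. Laurent expansion writes the transport of $s^{\mathsf p}(y)$ as
\[
 \sum_{y'}\mathsf T^{\mathsf p,\mathsf p'}(y,y')\,s^{\mathsf p'}(y')
\]
with constant coefficients. Transport has norm $O(e^{\delta|v|})$. By Cauchy's inequalities, a nonzero coefficient requires $v\cdot(y'-y)\ge-\delta|v|$ whenever $v\cdot u>0$ and $v\cdot u'>0$. Equivalently,
\begin{equation}\label{eq:support}
 \mathsf T^{\mathsf p,\mathsf p'}(y,y')\ne0
 \quad\Longrightarrow\quad
 \operatorname{dist}\bigl(y'-y,\ \R_{\ge0}u+\R_{\ge0}u'\bigr)\le\delta .
\end{equation}
These matrices compose, and each entry of a product is a finite sum.

If $\delta$ is small and $y'$ is the continuation of $y$, then $\mathsf T^{\mathsf p,\mathsf p'}(y,y')=1$. Indeed, by Duhamel's formula the transports of $\nabla_\zeta$ and $\nabla_\zeta^\dec$ differ by $O(e^{(\delta-c)|v|})$. Along $\R_{>0}u$, the transport of $s^{\mathsf p}(y)$ therefore differs from $s^{\mathsf p'}(y')$ by $O(e^{(2\delta-c)|v|}e^{-v\cdot y'})$, and we take $2\delta<c$. This has the following consequence.
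\begin{enumerate}
\item[$(*)$] For good pairs close to an arbitrary pair $(z_*,u_*)$, the entries of $\mathsf T$ indexed by a given bounded set are those of the identity matrix, except possibly at chords that have direction $u_*$ over $z_*$.
\end{enumerate}

For a chord $(y,y')$ over $z$, we define its \emph{Stokes multiplier} by
\[
 \mu(y,y')=\mathsf T^{(z,u_+),(z,u_-)}(y,y').
\]
Here $u_+$ and $u_-$ are good directions close to that of the chord, on its counterclockwise and clockwise sides. By~\eqref{eq:support} with $\delta=0$, their choice does not matter.

\subsection{The network rules}

\begin{proposition}\label{prop:rules}
The Stokes multipliers satisfy \textup{(R1)} and \textup{(R2)}.
\end{proposition}

\begin{proof}
For fixed $z$, subdivide the arc from $u_+$ to $u_-$ finely and multiply the corresponding matrices. This expresses $\mathsf T^{(z,u_+),(z,u_-)}(y,y')$ as a sum of signed products of multipliers. The sum is over the broken lines from $y$ to $y'$ with vertices in the orbit whose directions lie in the arc and turn strictly clockwise.

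In the situation of (R2), choose $u_\pm$ so close together that all orbit points of the parallelogram with diagonal $[y_0,y_l]$ and sides parallel to $u_\pm$ lie on the diagonal. The entry is then $\mu(y_0,y_l)$. By $(*)$ at the two good pairs $(z,u_\pm)$, the entry is unchanged when they are replaced by nearby good pairs $(z',u'_\pm)$. Expanding it over $z'$ gives (R2).

For (R1), let $q$ be a center over $p$, let $e=e_p$, and let $g$ be the rotation about $q$ through $2\pi/e$. By (R2), the numbers $\mu_k=\mu(y,g^ky)$, $0<k<e$, are constant for $y$ near $q$. Fix an irrational $u$ and put $y(\varphi)=q+\varepsilon ue^{\ii\varphi}$. We take $\varepsilon$ small and such that $\varphi=0$ gives a good pair. Along this circle we use a continuous square root of $z'$. At $y(\varphi+2\pi k/e)$ it differs by $(-1)^k$ from the root prescribed by our convention.

Restrict the matrices $\mathsf T$ to the $e$ orbit points on the circle. For paths that make at most two turns of the circle, these blocks compose. Indeed, by~\eqref{eq:support}, an intermediate point in a product lies within $O(\varepsilon)$ of $q$. Hence the block $\bar M$ of the monodromy satisfies the relation of Lemma~\ref{lem:monodromy}.

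By $(*)$, the blocks are locally trivial except at pairs for which a chord of the circle has the given direction. Near such a pair, the remaining pairs form two components. The passage from one component to the other may be computed at fixed $z$, where it is given by the multipliers. The chord from $y(\varphi)$ to $y(\varphi+2\pi k/e)$ turns counterclockwise as $\varphi$ increases, and it has direction $u$ at $\varphi_k=3\pi/2-\pi k/e$.

Let $t(\varphi)$ be the section indexed by $y(\varphi)$, carried back to $\varphi=0$ by the blocks. It is constant on $(-\pi/2,\pi/2)$ and on $(3\pi/2,5\pi/2)$. The second interval contains every $\varphi_k+2\pi k/e$. Therefore
\[
 t(\varphi_k-0)=t(\varphi_k+0)+(-1)^k\mu_k\bar M^kt(2\pi),\qquad
 t(0)=(-1)^{e-1}\bar M^et(2\pi).
\]
With $\mu_0=\mu_e=1$, we obtain $\sum_{k=0}^e(-1)^k\mu_k\bar M^kt(2\pi)=0$.

The same formulas express each basis vector $\bar M^kt(2\pi k/e)$ as a polynomial in $\bar M$ applied to $t(2\pi)$. Thus $t(2\pi)$ is cyclic, and the minimal polynomial of $\bar M$ has degree $e$. Comparison with Lemma~\ref{lem:monodromy} gives $\mu_k=\chi_{p,k}$.
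\end{proof}

\begin{proposition}\label{prop:wall}
For every primitive $\beta$ we have $\tilde f_\beta=f_\beta$. The coefficients of $f_\beta$ are integral polynomials in the $\chi_{p,k}$.
\end{proposition}

\begin{proof}
Put $F(y)=1+\sum_{k\ge1}\mu(y,y+k\beta)x^k$. Off the streets, the orbit meets $y+\R\beta$ only in $y+\Z\beta$, so $F$ is locally constant there by (R2). Lemma~\ref{lem:frames} and~\eqref{eq:tilde} give
\begin{equation}\label{eq:quasi}
 F(y+\gamma)=F(y)\tilde f_\beta(x)^{\langle\gamma,\beta\rangle}.
\end{equation}
At a general point of the segment of $g$, the line also contains $gy+\Z\beta$. Listing the clockwise broken lines on the two sides of the street, we get from (R2)
\[
 F^r(y)=F(y)=F^l(y)-\mathsf a_g^lF^l(gy)\mathsf b_g^l,\qquad
 \mathsf a_g^lF^l(gy)=\mathsf a_g=F^r(y)\mathsf a_g^r .
\]
The minus sign appears because $\angle g+\angle g^{-1}=2\pi$. Hence $F^l=F^r(1+\mathsf a_g^r\mathsf b_g^l)$.

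By~\eqref{eq:quasi}, $\tilde f_\beta^{\langle\gamma,\beta\rangle}$ is the product of the factors $(1+\mathsf a_g^r\mathsf b_g^l)^{\pm1}$ over the streets crossed by $[y,y+\gamma]$. Taking $\langle\gamma,\beta\rangle=1$ gives integrality. Now average the logarithm over $y\in\C/\Gamma$. The translates of an element $d_g\,\dd t$ of a street are crossed $\langle d_g,\gamma\rangle\,\dd t$ times on average, counted with sign. Thus
\[
 \langle\gamma,\beta\rangle\log\tilde f_\beta
 =\sum_{[g]}\langle d_g,\gamma\rangle\int_0^1\log(1+\mathsf a_g^r\mathsf b_g^l)\,\dd t .
\]
Pairing $g$ with $g^\vee$ and using $d_g+d_{g^\vee}=-\beta$ gives~\eqref{eq:wall}.
\end{proof}

\section{Comparison of the Hitchin and semiflat metrics}\label{sec:metric}

We restrict the charts to a twistor line to obtain the integral equation. Its expansion at $\zeta=0$ gives the K\"ahler form. We put $\vartheta=\re\Upsilon$, with $\Upsilon$ as in Lemma~\ref{lem:projected}, and we fix $\phi$.

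\subsection{The integral equation}

\begin{proof}[Proof of Theorem~\ref{thm:GMN}]
Fix a point of the sector, and put $T_\phi=\re(e^{-\ii\phi}\lambda)$. By~\eqref{eq:v}, for $T_0$ large, $\X^u(\zeta)$ is defined whenever $e^{-\ii\phi}\zeta$ makes an angle at most $\pi/6$ with $u$. Define $\X_\gamma(\zeta)$ as the limit of $\X^u_\gamma(\zeta)$ when $u$ tends to the direction $u_*$ of $e^{-\ii\phi}\zeta$. If $u_*$ is rational, we consider only $\gamma\in\R u_*$. Then the two one-sided limits agree.

We assume that the angle between $u_*$ and every lattice vector $\beta\notin\R_{\ge0}u_*$ is at least $c|\beta|^{-3}$, for some $c>0$. This holds for all rational directions and for almost all others.

Partition the circle by irrational directions $u_a\ne u_*$. Between $e^{\ii\phi}u_{a-1}$ and $e^{\ii\phi}u_a$ choose a ray that avoids $\zeta$. Consider the function that equals $\log(\X^{u_a}_\gamma/\X^0_\gamma)$ on the sector containing $e^{\ii\phi}u_a$. By Proposition~\ref{prop:half} it is bounded, and its limits at $0$ and $\infty$ are $\im\Upsilon_\gamma$ and $-\im\Upsilon_\gamma$. Its jumps~\eqref{eq:jump} extend to sectors about the rays and decay exponentially in $\rho$.

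The integral of these jumps against $\frac1{4\pi\ii}\frac{\zeta'+\zeta}{\zeta'-\zeta}\frac{\dd\zeta'}{\zeta'}$ is also bounded, has the same jumps, and has opposite limits at $0$ and $\infty$. By Liouville's theorem the two functions coincide.

In each gap that does not contain $u_*$, rotate the contour of the term indexed by $\beta$ to $\mathsf r_\beta$. In the remaining gap, rotate the contour away from $\zeta$ through a fixed small angle. Each integrand is then at most $C|\beta|^3e^{-\rho T|\beta|/4}$, uniformly in the partition. As the mesh tends to zero, $k_\beta(\gamma)$ tends to $\langle\gamma,\beta\rangle c_\beta$ by~\eqref{eq:tilde} and Proposition~\ref{prop:wall}. The contribution of the remaining gap tends to zero, because each $\beta$ either leaves that gap or is parallel to $\gamma$. Dominated convergence proves~\eqref{eq:GMN}.

We next solve the equation. For $\zeta\in\mathsf r_\gamma$ and $\zeta'\in\mathsf r_\beta$ we have
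\[
 |\langle\gamma,\beta\rangle|\,\Bigl|\frac{\zeta'+\zeta}{\zeta'-\zeta}\Bigr|\le C|\gamma||\beta|,\qquad
 |c_\beta\X^0_\beta|(\zeta')\le e^{-\rho(\zeta')|\beta|(T_\phi-C\Sigma)}.
\]
The first bound holds because the intersection number contains the sine of the angle between the rays. We also have $\int_0^\infty e^{-(s+1/s)y}\,\dd s/s=2K_0(2y)$.

Use the norm $\sup_\gamma\sup_{\mathsf r_\gamma}|\gamma|^{-1}|\log(\X_\gamma/\X^0_\gamma)|$. On its unit ball, the size and the Lipschitz constant of the right side of~\eqref{eq:GMN} are at most
\begin{equation}\label{eq:eps}
 \varepsilon_*=C\sum_{c_\beta\not\equiv0}K_0\bigl(2|\beta|(T_\phi-C\Sigma)\bigr).
\end{equation}
Powers of $|\beta|$ and $\rho$ have been absorbed into $C\Sigma$. For large $T_0$ the map is a contraction, and (i) follows.

These estimates persist when $\lambda,\bar\lambda,\vartheta$ are treated as independent complex variables within distance one of a real point. The solution is holomorphic in them. Hence $\log(\X/\X^0)$ is $O(\varepsilon_*)$ together with all its derivatives in $(\lambda,\vartheta)$.

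Put $\mathcal I^j_\beta=\int_{\mathsf r_\beta}\zeta^{-j}c_\beta\X_\beta\,\dd\zeta/\zeta$. Along an irrational ray satisfying the angle condition, expansion of the kernel gives
\begin{equation}\label{eq:expand}
 \begin{gathered}
 \log\X_\gamma=-Z_\gamma/\zeta-\ii\Upsilon_\gamma-\zeta(\bar Z_\gamma+\Xi_\gamma)+O(\zeta^2),\\
 \Upsilon_\gamma=\vartheta_\gamma+\frac1{4\pi}\sum_\beta\langle\gamma,\beta\rangle\mathcal I^0_\beta,\qquad
 \Xi_\gamma=\frac\ii{2\pi}\sum_\beta\langle\gamma,\beta\rangle\mathcal I^1_\beta .
 \end{gathered}
\end{equation}
This expansion may be differentiated in $(\lambda,\vartheta)$. Its constant term is identified with $\Upsilon$ by Proposition~\ref{prop:half}(ii). Lemma~\ref{lem:projected} then gives (iii).

Write $[P,P']=P_A\wedge P'_B-P_B\wedge P'_A$ and $\kappa=|Z_A'|^2\im\tau$, so that $[\bar Z',Z']=2\ii\kappa$. If $P'_\gamma=\langle\gamma,\beta\rangle$, then $[P,P']=-P_\beta$. Pairing the identity $qZ'-\bar q\bar Z'=2(\Upsilon-\vartheta)$ with $\bar Z'$ gives
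\begin{equation}\label{eq:q}
 q=\frac{\ii}{4\pi\kappa}\sum_\beta\bar Z_\beta'\,\mathcal I^0_\beta,\qquad
 \hat\theta=\vartheta-\re(qZ').
\end{equation}
The last expression is a smooth function of $(\lambda,\vartheta)$, and on each fiber it is $C^1$-close to the identity. So $(\lambda,\vartheta)$ are smooth coordinates. Finally, for irrational $u_*$ we have $\X=\X^{u_*}$, where $u_*$ does not depend on the point. Thus (ii) is Proposition~\ref{prop:half}(iii).
\end{proof}

\subsection{The first correction}

We expand $c_\beta=\sum_\nu a_{\beta,\nu}e^\nu$ in weights $\nu\in\mathfrak h$, where $e^\nu=\exp2\pi\ii(\nu|\alpha+\zeta^{-1}\sigma-\zeta\bar\sigma)$. For fixed $\beta$ and large $T$, rotation of the contour gives
\begin{equation}\label{eq:Bessel}
 \varphi_\beta:=\int_{\mathsf r_\beta}c_\beta\X^\sfm_\beta\frac{\dd\zeta}\zeta
 =2\sum_\nu a_{\beta,\nu}\,e^{2\pi\ii(\nu|\alpha)-\ii\hat\theta_\beta}
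 K_0\bigl(2|Z_\beta-2\pi\ii(\nu|\sigma)|\bigr).
\end{equation}

\begin{proposition}\label{prop:metric}
If $c_\beta(\zeta)\equiv0$ for $|\beta|^2<N$, then
\[
 \omega_I-\hat\omega_\sfm=-\frac\ii{2\pi}\,\partial\bar\partial\sum_\beta\varphi_\beta+O\bigl(T^{-1}e^{-4\sqrt NT}\bigr).
\]
For every $N'\ge1$ we have $\sum_{|\beta|^2\ge N'}\varphi_\beta=O(T^{-1/2}e^{-2\sqrt{N'}T})$. Both bounds hold with all derivatives, uniformly for bounded $\sigma$.
\end{proposition}

\begin{proof}
Near a given point we fix $\phi$ equal to the argument of $\lambda$ at that point. Then $\varepsilon_*=O(T^{-1/2}e^{-2\sqrt NT})$, and the estimate leading to~\eqref{eq:eps} gives the bound on the tail. The constant term of~\eqref{eq:Darboux}, computed from~\eqref{eq:expand}, is
\begin{equation}\label{eq:exact}
 \omega_I=\dd\Upsilon_A\wedge\dd\Upsilon_B-[\dd Z,\dd\bar Z]-[\dd Z,\dd\Xi].
\end{equation}
Substitute $\Upsilon=\hat\theta+qZ'$ and put $\xi=[Z',\dd\hat\theta]$, which is a $(1,0)$-form. By~\eqref{eq:expand} and~\eqref{eq:q},
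\begin{align*}
 \omega_I-\hat\omega_\sfm&=\dd\bigl(q\xi+[\dd Z,\Xi]\bigr)+O(\varepsilon_*^2)\\
 &=\frac\ii{2\pi}\,\dd\sum_\beta\Bigl(\frac{\bar Z'_\beta\,\xi}{2\kappa}\,\mathcal I^0_\beta-\mathcal I^1_\beta\,\dd Z_\beta\Bigr)+O(\varepsilon_*^2).
\end{align*}
Replacing $\X_\beta$ by $\X_\beta^\sfm$ in the integrals changes the sum and its derivatives by $O(\varepsilon_*^2)$. The $(1,0)$-part of $\dd\hat\theta_\beta$ is $\ii\bar Z'_\beta\xi/(2\kappa)$. So after this replacement the summand is $\partial\varphi_\beta$, and we conclude with $\dd\partial=-\partial\bar\partial$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:leading}]
Take $N=1$ and $N'=N_1$, which is the second squared length in $\Gamma$ and is less than $4$. We have $2T=R/\sqrt b$. By Proposition~\ref{prop:short}, $c_\beta$ is the character of $V_\beta$ when $|\beta|=1$, and $V_{-\beta}$ is dual to $V_\beta$. Now apply~\eqref{eq:Bessel}.
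\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
By Lemma~\ref{lem:shift}, $\delta=\hat\theta-\theta$ is a real-analytic function of $\sigma/\lambda$ that vanishes at zero. Hence $\nabla^k\dd\delta=O(T^{-2-k})$, and
\[
 \dd\delta_B-\tau_\infty\dd\delta_A=-2\pi n(\alpha|\sigma)\lambda^{-2}\dd\lambda+O(T^{-3}).
\]
Since $\hat\omega_\sfm-\omega_\sfm=[\dd\theta,\dd\delta]+\dd\delta_A\wedge\dd\delta_B$, both assertions hold for $\hat g_\sfm-g_\sfm$. The difference $g_H-\hat g_\sfm$ is exponentially small by Theorem~\ref{thm:leading}. By~\eqref{eq:periods}, the semiflat tensors approach the flat ones to order two.
\end{proof}

\section{Exceptional characters and decay rates}\label{sec:rates}

It remains to find the parameters for which the first coefficients vanish. Until the last subsection we take $\sigma=0$ and regard $c_\beta$ as a trigonometric polynomial on $\mathfrak h$. Then $\chi_{p,e_p-k}=\bar\chi_{p,k}$. All the $\chi_{p,k}$ vanish at $\alpha^\circ$, and they are local coordinates there because the $m_{p,j}$ are distinct.

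\subsection{Weyl invariance}

The abelianization of $G$ is generated by the primitive counterclockwise rotations $g_p$, with relations $e_pg_p=0$ and $g_0+g_1+g_\infty=0$. We give $\chi_{p,k}$ the degree $kg_p$. By~\eqref{eq:products}, $\mu(y,gy)$ is homogeneous, of degree equal to the class of $g$. So the degree of $c_\beta$ is the class of the translation by $\beta$. The weights of degree zero are exactly the elements of $Q$. Therefore
\begin{equation}\label{eq:center}
 \beta\in(1-e^{2\pi\ii/n})\Gamma\quad\Longrightarrow\quad\text{all weights of $c_\beta$ lie in $Q$.}
\end{equation}
Every $\beta$ is a sum of vectors of length one. By Proposition~\ref{prop:short}, the weights of $c_\beta$ therefore always lie in the dual lattice of $Q$.

\begin{proof}[Proof of Theorem~\ref{thm:Weyl}]
In view of Proposition~\ref{prop:wall}, we need only show that $c_\beta$ is $W$-invariant. Let $\alpha\in\mathscr A$ be generic and let $w\in W$. Permutations and integer translations of sum zero at each puncture carry $w\alpha$ to some $\alpha'\in\mathscr A$, without changing the $\chi_{p,k}$.

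The periods of $\M_{\alpha,0}$ and $\M_{\alpha',0}$, computed in~\cite{DFY}, differ by a product of reflections in classes of square $-2$. By~\cite[Propositions~9.4--9.6]{Cao}, the two hyperk\"ahler structures can therefore be placed on one manifold so that they have order two in the same ALG chart and have equal periods. The Torelli theorem~\cite[Theorem~1.5]{CVZ} states that two such structures are related by a diffeomorphism $\Psi$ preserving the metric and the ordered triple.

Being $I$-holomorphic, $\Psi$ covers an affine automorphism of the Hitchin base. We lift it to the covers of the ends. On the fiber coordinate $V=\theta_B-\tau_\infty\theta_A$ it acts by $V\mapsto a^{-1}V+s(\lambda)$, where $a$ is a unit of $\Gamma$. It preserves $\Omega$, so it acts on the base by $\lambda\mapsto a\lambda$. Both metrics are exponentially close to $g_0$. Hence the holomorphic function $s'(\lambda)$ decays exponentially in all directions, and it must vanish.

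It follows that $\Psi^*\X^\sfm_\gamma=\varsigma(\gamma)\X^\sfm_{a\gamma}$ for a character $\varsigma$ of $\Gamma$. Uniqueness in Proposition~\ref{prop:half} gives $\Psi^*\X^u_\gamma=\varsigma(\gamma)\X^{au}_{a\gamma}$. Comparing jumps, we obtain
\[
 \varsigma(\beta)\,c_\beta(w\alpha)=c_{a\beta}(\alpha).
\]
For $|\beta|=1$ we already know that $c_\beta$ is invariant. If $n=3$, the product of these relations over the cube roots of unity is $c_1(\alpha)^3=c_a(\alpha)^3$. Since $c_{-1}=\bar c_1$ and $\alpha$ is generic, this forces $a^3=1$. For $n=4,6$ every unit satisfies $a^n=1$. So $c_{a\beta}=c_\beta$ in all cases, and the relations for $|\beta|=1$ give $\varsigma=1$.
\end{proof}

\subsection{The common zeros of the first coefficients}

\begin{lemma}\label{lem:degree}
Let $\beta$ be primitive, let $D'\subset D$, and let $m$ be a positive integer. Suppose that $m\re(q/\beta)\in\Z$ for every center $q$ over $D'$. Then $c_{k\beta}$ has total degree at most $km$ in the variables $\chi_{p,j}$ with $p\in D'$.
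\end{lemma}

\begin{proof}
Put $H(y)=\lfloor m\re(y/\beta)\rfloor$. We claim that $\mu(y,gy)$ has degree at most $H(gy)-H(y)$ for chords whose direction is irrational and close to that of $\beta$. Since $\re\frac1{a_g-1}=-\frac12$, along the ray of $g$ the function $\re(y/\beta)$ decreases and $\re(gy/\beta)$ increases. The proposed bound is thus nonnegative and nondecreasing along the ray. It is at least one if $q_g$ lies over $D'$, and it is additive over the products~\eqref{eq:products}. This proves the claim by induction.

Since $H(y+\beta)=H(y)+m$, the coefficient of $x^k$ in $\mathsf a^r_g\mathsf b^l_g$ has degree at most $km$ for almost every $t$. The same is then true of~\eqref{eq:wall}.
\end{proof}

We number the fundamental weights $\varpi_i$ as in Bourbaki, and put $O_\nu=\sum_{\nu'\in W\nu}e^{\nu'}$. Let $\varpi=\varpi_1,\varpi_7,\varpi_8$ for $n=3,4,6$. For $N\in\mathcal N_n$, let $c^{(N)}$ be one coefficient $c_\beta$ with $|\beta|^2=N$. We arrange that $c^{(1)}$ is $O_\varpi$ plus a constant. Let $\mathcal S$ be the span of the $O_\nu$ with
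\[
 \begin{array}{ll}
 \nu\in\{0,\varpi_2,\varpi_1+\varpi_6\}&(E_6),\\
 \nu\in\{0,\varpi_1,\varpi_6,2\varpi_7\}&(E_7),\\
 \nu\in\{0,\varpi_8,\varpi_1,\varpi_7,2\varpi_8\}&(E_8).
 \end{array}
\]
These are the orbits of differences of two elements of $W\varpi$. In particular $|c^{(1)}|^2$ and $|\nabla c^{(1)}|^2$ belong to $\mathcal S$.

\begin{lemma}\label{lem:basis}
A basis of $\mathcal S$ consists of $1$, $|c^{(1)}|^2$ and the following coefficients:
\[
 c^{(3)}\quad(E_6),\qquad c^{(2)},c^{(4)}\quad(E_7),\qquad c^{(1)},c^{(3)},c^{(4)}\quad(E_8).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:degree} with $D'=\{0\}$, so that the centers are the points of $\Gamma$. We may take $m=2$ for $(n,|\beta|^2)=(3,3),(4,2),(6,3)$, and $m=1$ for $n=4$, $\beta=1$. Thus each coefficient in the list, other than $c^{(4)}$ in type $E_8$, has degree at most two in the $\chi_{0,j}$. For $c^{(1)}$ in type $E_8$, this is read from Proposition~\ref{prop:short}.

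A weight of $\chi_{p,j}$ has product at most one with a root supported at $p$. By $W$-invariance, each dominant weight of these coefficients has product at most two with the highest root. The products of the $\varpi_i$ with the highest root are
\[
 (1,2,2,3,2,1),\qquad(2,2,3,4,3,2,1),\qquad(2,3,4,6,5,4,3,2).
\]
Together with~\eqref{eq:center}, this places the coefficients in $\mathcal S$. In type $E_8$ it shows that only $0,\varpi_8,\varpi_1$ occur in $c^{(3)}$.

For $n=6$ and $\beta=1$ we may take $D'=\{0,1\}$ and $m=2$. The sum of a root supported at $0$ and a root supported at $1$ has square $4$, so it lies in $W\varpi_1$. The dominant weights of $c^{(4)}$ thus satisfy $(\nu|\varpi_1)\le4$. Since $(\varpi_i|\varpi_1)=4,5,7,10,8,6,4,2$, we get $c^{(4)}\in\mathcal S$.

By Proposition~\ref{prop:quadratic}, the listed coefficients vanish at $\alpha^\circ$ and have independent quadratic terms. The function $|c^{(1)}|^2$ vanishes there to order four. So all these functions are independent, and their number is $\dim\mathcal S$.
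\end{proof}

\begin{proposition}\label{prop:zeros}
If $\alpha\in\mathfrak h$ and $c^{(N)}(\alpha)=0$ for all $N\in\mathcal N_n$, then $\alpha\in W\alpha^\circ+Q$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basis}, each function in $\mathcal S$ takes the same value at $\alpha$ and $\alpha^\circ$. So does $O_\varpi$. Applying this to $|\nabla c^{(1)}|^2$ shows that $\nabla O_\varpi$ vanishes at both points.

For a fundamental weight $\nu$ we have
\begin{equation}\label{eq:gradient}
 (\varpi|\nu)\,O_\varpi O_\nu+\frac1{4\pi^2}(\nabla O_\varpi|\nabla O_\nu)
 =\sum_{\varpi'\in W\varpi,\ \nu'\in W\nu}\bigl((\varpi|\nu)-(\varpi'|\nu')\bigr)e^{\varpi'+\nu'}.
\end{equation}
The factors on the right are nonnegative integers. The longest weights that occur are those for which the factor is one.

Let $\nu^+$ be $\varpi+\nu$ minus the sum of the simple roots on the path joining the nodes of $\varpi$ and $\nu$ in the Dynkin diagram. It is one of these longest weights, and we claim that they all lie in $W\nu^+$. We may assume that $\nu'=\nu$ and that $\varpi'$ is dominant for the stabilizer of $\nu$. The weight $\varpi'$ is minuscule or is a positive root, so $\varpi'+\nu$ is dominant. The support of $\varpi-\varpi'$ is connected and contains both nodes. Hence $\varpi'+\nu\le\nu^+$, and equality of lengths proves the claim.

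The right side of~\eqref{eq:gradient} is thus a positive multiple of $O_{\nu^+}$ plus orbit sums of shorter weights. The map $\nu\mapsto\nu^+$ gives the following chains, along which the length increases:
\[
 \begin{array}{lll}
 E_6:&\varpi_1\mapsto\varpi_3\mapsto\varpi_4,&\\
 E_7:&\varpi_1\mapsto\varpi_2\mapsto\varpi_3,&\varpi_6\mapsto\varpi_5\mapsto\varpi_4,\\
 E_8:&\varpi_1\mapsto\varpi_2\mapsto\varpi_3,&\varpi_7\mapsto\varpi_6\mapsto\varpi_5\mapsto\varpi_4.
 \end{array}
\]

We now prove $O_\nu(\alpha)=O_\nu(\alpha^\circ)$ for all dominant $\nu$, by induction on $|\nu|$. If $\nu$ is a sum of two nonzero dominant weights, we use the product of their orbit sums. For the fundamental weights in the definition of $\mathcal S$, and for $\varpi$, the equality is known. In type $E_6$, the cases of $\varpi_6$ and $\varpi_5$ follow from those of $\varpi_1$ and $\varpi_3$ by complex conjugation. Every other fundamental weight is the target of an arrow above, and~\eqref{eq:gradient} applies. Since the orbit sums separate the orbits of $W\ltimes Q$, the proposition follows.
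\end{proof}

\subsection{The possible exponents}

\begin{proof}[Proof of Theorem~\ref{thm:rates}]
(i) All $c_\beta$ vanish at $\alpha^\circ$, and hence on $W\alpha^\circ+Q$ by Theorem~\ref{thm:Weyl}. Then~\eqref{eq:exact} gives $g_H=g_0$. The root $\alpha\mapsto\sum_p\alpha_{p,0}$ takes the value $-1$ at $\alpha^\circ$, so these parameters are not admissible.

(ii) Suppose that $c^{(N)}(\zeta)\equiv0$ for all $N\in\mathcal N_n$. The functions $\exp2\pi\ii(s/\zeta-\zeta\bar s)$ with distinct $s$ are linearly independent. So in each $c^{(N)}$, the terms with a given value of $(\nu|\sigma)$ cancel among themselves. It follows that these trigonometric polynomials vanish on $\alpha+\R\re\sigma+\R\im\sigma$. By Proposition~\ref{prop:zeros} this set is discrete, and we are in case (i).

Otherwise, let $N$ be the least value of $|\beta|^2$ with $c_\beta(\zeta)\not\equiv0$. The set $\mathcal N_n$ consists of the first few squared lengths in $\Gamma$, so $N\in\mathcal N_n$. Proposition~\ref{prop:metric} gives the upper bounds. For $|\beta|^2=N$, formula~\eqref{eq:Bessel} yields
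\[
 \varphi_\beta=\Bigl(\frac{\pi}{|\beta|T}\Bigr)^{1/2}e^{-2|\beta|T-\ii\hat\theta_\beta}
 \Bigl(c_\beta\Bigl(\frac{\lambda\beta}{|\lambda\beta|}\Bigr)+O(T^{-1})\Bigr).
\]
Choose $\beta$ and $\arg\lambda$ so that this value of $c_\beta$ is nonzero. On a fiber, $\partial\bar\partial$ is a multiple of the Laplacian. Taking the Fourier coefficient of $e^{-\ii\hat\theta_\beta}$ in Proposition~\ref{prop:metric} gives the lower bound.

(iii) We take $\sigma=0$. A generic weight has $N=1$. For the other values we construct common zeros of the earlier coefficients near $\alpha^\circ$. It suffices to find a regular common zero. Indeed, at a point of a reflection hyperplane, the differentials of invariant functions annihilate the normal vector. A regular zero set is therefore transverse to all such hyperplanes, and it contains admissible points arbitrarily close by.

We use the coordinates $\chi$ and the quadratic terms $q^{(N)}$ of Proposition~\ref{prop:quadratic}. Coordinates that are not specified, directly or by conjugation, are zero. By rescaling and the implicit function theorem, a regular zero of the quadratic terms gives regular zeros of the coefficients.

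The point $\chi_{0,1}=1$ for $n=3,4$, and the point $\chi_{0,2}=1$ for $n=6$, is a regular zero of $q^{(1)}$ at which $q^{(N_1)}\ne0$. This realizes $N=N_1$. For $n=4$, the point $\chi_{0,1}=\chi_{0,2}=-\chi_{1,2}=1$ is a regular common zero of $q^{(1)}$ and $q^{(2)}$. By (ii), this realizes $N=4$.

For $n=6$ we have $q^{(3)}-q^{(1)}=|\chi_{0,2}-\chi_{1,1}|^2$, so we need a cubic term. Let $K$ be the cubic part of $c^{(3)}-c^{(1)}$, restricted to the subspace $\chi_{0,2}=\chi_{1,1}$. By the proof of Lemma~\ref{lem:basis}, the longest weights of $c^{(3)}$ are the vectors of square $4$ in $Q$. The highest weight of $\chi_{0,1}^2\chi_{1,2}$ is one of them, so this monomial occurs in $c^{(3)}$. It does not occur in $c^{(1)}$. On the subspace it could cancel only against $\chi_{0,1}^2\chi_{0,4}$, which is excluded by the degree bound. Thus it occurs in $K$.

On the same subspace,
\[
 q^{(1)}=\chi_{0,1}\chi_{0,5}+3\chi_{1,1}\chi_{1,2}+\chi_{\infty,1}(\chi_{0,3}+\chi_{\infty,1})
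\]
has signature $(5,1)$. None of its monomials divides $\chi_{0,1}^2\chi_{1,2}$, so it does not divide $K$. Since $K$ is odd, there is a real vector $\xi$ in the subspace with $q^{(1)}(\xi)=0$ and $K(\xi)<0$.

Substitute $\chi=t^2\xi+t^3w$, with $w$ in the $\chi_{0,2}$ direction. As $t\to0$,
\[
 \bigl(t^{-4}c^{(1)},\ t^{-6}(c^{(3)}-c^{(1)})\bigr)\longrightarrow\bigl(q^{(1)}(\xi),\ |w|^2+K(\xi)\bigr).
\]
The limit has a regular zero at $|w|^2=-K(\xi)$. This realizes $N=4$.
\end{proof}

\appendix

\section{The first coefficients}

In this appendix we abbreviate $\chi_{\infty,1}$ to $\chi_\infty$ when $n=4,6$.

\begin{proposition}\label{prop:short}
Let $|\beta|=1$. For $n=3$,
\[
 c_\beta=\chi_{0,1}\chi_{1,2}+\chi_{1,1}\chi_{\infty,2}+\chi_{\infty,1}\chi_{0,2}
\]
if $\beta/(e^{2\pi\ii/3}-1)$ lies over the puncture $1$, and $c_{-\beta}$ is the dual expression. For $n=4$,
\[
 c_\beta=\chi_{0,1}\chi_{1,3}+\chi_{0,3}\chi_{1,1}+\chi_\infty(\chi_{0,2}+\chi_{1,2}).
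\]
For $n=6$,
\begin{align*}
 c_\beta={}&\chi_{0,1}\chi_{0,5}+\chi_{1,1}\chi_{1,2}+\chi_\infty^2
 +\chi_{0,2}\chi_{1,2}+\chi_{0,4}\chi_{1,1}+\chi_{0,3}\chi_\infty\\
 &+\chi_\infty(\chi_{0,1}\chi_{1,1}+\chi_{0,5}\chi_{1,2}).
\end{align*}
These are the characters of the representations $V_\beta$ in Table~\ref{tab}.
\end{proposition}

\begin{proof}
The linear term of~\eqref{eq:wall} is
\[
 c_\beta=\frac12\sum_{[g]}\int_0^1\mu(y_t,gy_t)\,\mu(gy_t,y_t+\beta)\,\dd t .
\]
The second factor is the multiplier of $g^\vee$ at parameter $1-t$. The center of $g^\vee$ lies in the orbit of the endpoint $q_g+d_g$.

For $|\beta|=1$ the streets are mirrors of the triangle group with angles $\pi/e_p$, so they meet only at centers. If the open segment of $g$ contains no center, then (R1) and (R2) show that the integrand is $\chi_g\chi_{g^\vee}$.

For $n=3$ and $n=4$ no open segment contains a center. When $n=3$, translation by $d_g$ permutes the three centers in $\C/\Gamma$ cyclically. When $n=4$ and $a_g=\pm\ii$, it exchanges the two centers of order four. When $n=4$ and $a_g=-1$, it pairs each of those with a center of order two. This gives the first two formulas.

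Now let $n=6$ and $\angle g=\pi k/3$. For $k=3$, translation by $d_g$ pairs the origin with one center of order two and pairs the other two with each other. This contributes $\chi_{0,3}\chi_\infty+\chi_\infty^2$. For each of $k=2,4$, two segments join a center of order six to a center of order three. Together they contribute $\chi_{0,2}\chi_{1,2}+\chi_{0,4}\chi_{1,1}$.

One segment remains for each $k\in\{1,2,4,5\}$, and its midpoint is a center $q$ of order two. We write $b_k$ for its initial value. Thus, with indices modulo six,
\[
 b_1=\chi_{0,1},\qquad b_2=\chi_{1,1},\qquad b_4=\chi_{1,2},\qquad b_5=\chi_{0,5}.
\]

Let $g_q$ be the half-turn about $q$, and put $y=q+\varepsilon\beta e^{\ii\varphi}$ with $\varepsilon$ small. Up to errors $O(\varepsilon)$ in $\varphi$, the chord $(y,gy)$ contains another orbit point in just two positions. It contains $g_qy$ at $\varphi=\pi$, and it contains $gg_qy$ at $\varphi=-\angle g$. The segment enters the circle at $\varphi=(\pi-\angle g)/2$. The short arc from there to $\varphi=0$ avoids both positions, so $\mu(y,gy)=b_k$ at $\varphi=0$. Applying this to $gg_q$ gives $\mu(g_qy,gy)=b_{k+3}$ at $\varphi=\pi$.

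We pass to the opposite point of the circle counterclockwise if $\angle g<\pi$, and clockwise otherwise. We then cross only the position $\varphi=\pi$. In the first case $g_qy$ moves from the right of the chord to its left, and the sign in (R2) is negative. In the second case it moves from left to right, and the sign is positive. In both cases the value on the second half of the segment is $b_k+\chi_\infty b_{k+3}$. The four segments therefore contribute
\[
 \frac14\sum_k\Bigl(b_k(b_{-k}+\chi_\infty b_{3-k})+(b_k+\chi_\infty b_{k+3})b_{-k}\Bigr)
 =b_1b_5+b_2b_4+\chi_\infty(b_1b_2+b_4b_5).
\]

Finally we expand the three formulas in weights. The first consists of $27$ distinct vectors of square $4/3$ in one coset of $Q$ in its dual. The second consists of $56$ distinct vectors of square $3/2$ in the dual of $Q$. The third consists of the $240$ roots and eleven zero weights. This identifies the characters.
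\end{proof}

\begin{proposition}\label{prop:quadratic}
For every $\beta\ne0$ we have $c_\beta=\frac12\sum_{[g]}\chi_g\chi_{g^\vee}+O(\chi^3)$, where $g^\vee(y)=g^{-1}y+\beta$. The quadratic part $q^{(N)}$ of $c^{(N)}$ is given for $N=1$ by Proposition~\ref{prop:short}, and otherwise by
\begin{align*}
 n=3:\quad&q^{(3)}=\textstyle\sum_p\chi_{p,1}\chi_{p,2};\\
 n=4:\quad&q^{(2)}=\chi_{0,1}\chi_{0,3}+\chi_{1,1}\chi_{1,3}+\chi_{0,2}\chi_{1,2}+\chi_\infty^2,\\
 &q^{(4)}=q^{(2)}+\tfrac12(\chi_{0,2}-\chi_{1,2})^2;\\
 n=6:\quad&q^{(3)}=q^{(1)}+(\chi_{0,2}-\chi_{1,1})(\chi_{0,4}-\chi_{1,2}),\\
 &q^{(4)}=q^{(1)}+\tfrac12(\chi_{0,3}-\chi_\infty)^2 .
\end{align*}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:recursion}, to second order we may replace each multiplier in~\eqref{eq:wall} by its initial value. The coefficient of $x^k$ in $\mathsf a_g\mathsf b_g$ has $k$ terms. Their sums over $[g]$ are equal, because composition with a translation permutes the classes $[g]$. This proves the first formula.

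The classes with linear part $a$ correspond to the centers in $(a-1)^{-1}\Gamma/\Gamma$. The formula pairs each center with its translate by $\beta/(a-1)$. For $a$ of order six, this translation is trivial. For $a$ of order four, three or two, it is trivial exactly when $|\beta|^2$ is divisible by $2$, $3$ or $4$, respectively. For $n=4$, $|\beta|^2=2$ and $a=-1$, it exchanges the two centers of order four and also the two centers of order two. The other nontrivial translations that we need pair the centers as in the preceding proof. Summation gives the list.
\end{proof}

\end{document}
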